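# The Baire classes are pairwise non-isomorphic, and no lifting has bounded Borel rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal B_\alpha$ be the Banach space of bounded functions of Baire class $\alpha$ on $[0,1]$. We prove that for distinct countable ordinals $\alpha,\beta$ there is no bounded linear surjection from $\mathcal B_\beta$ onto $\mathcal B_\alpha$. This settles the isomorphism problem for the Baire classes. We also prove that no lifting for Lebesgue measure, Boolean or linear, takes its values in a fixed Borel class. Both results are theorems of ZFC. The main tool is the Baire-category form of Steel's forcing with tagged trees, as presented by Becker and Dougherty.

## 1. Introduction

For a Polish space $Y$, let $\mathcal B_0(Y)$ be the space of bounded continuous real functions on $Y$. For $0<\alpha\le\omega_1$, let $\mathcal B_\alpha(Y)$ consist of the pointwise limits of uniformly bounded sequences from $\bigcup_{\gamma<\alpha}\mathcal B_\gamma(Y)$. These are Banach spaces under the supremum norm, and $\mathcal B_{\omega_1}(Y)$ is the space of all bounded Borel functions. Write $\mathcal B_\alpha=\mathcal B_\alpha([0,1])$. *Operator* means bounded linear map.

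### The isomorphism problem

Are the spaces $\mathcal B_\alpha$ pairwise non-isomorphic? The best previous results that I know are these.

* Bade [1] proved that the natural copy of $\mathcal B_\alpha$ in $\mathcal B_\beta$ is uncomplemented for $\alpha<\beta$.
* Jayne [11] distinguished the classes up to isometry.
* Dashiell [7] proved that, for $0<\alpha<\omega_1$, the space $\mathcal B_\alpha$ is not isomorphic to a complemented subspace of any $C(\Omega)$ with $\Omega$ σ-Stonian. In particular it is not isomorphic to $\mathcal B_{\omega_1}$. He also distinguished $\mathcal B_1$ from the higher classes.

See [6] for a later account. To my knowledge, no pair $2\le\alpha<\beta<\omega_1$ had been distinguished up to isomorphism. We distinguish all pairs, and we also exclude quotients in both directions.

**Theorem A.** *Let $Y,Z$ be Polish spaces with $Y$ uncountable. If $\alpha<\omega_1$, $\beta\le\omega_1$ and $\alpha\ne\beta$, then no operator maps $\mathcal B_\beta(Z)$ onto $\mathcal B_\alpha(Y)$.*

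Thus the spaces $\mathcal B_\alpha$, $\alpha\le\omega_1$, are pairwise non-isomorphic. Of two with distinct countable indices, neither is isomorphic to a quotient or a complemented subspace of the other.

### Liftings of bounded rank

Let $\mathcal N$ be a σ-ideal of Borel subsets of $Y$. A *Borel lifting* is a Boolean homomorphism $\mathrm{Bor}(Y)/\mathcal N\to\mathrm{Bor}(Y)$ that selects a member of each equivalence class.

For Lebesgue measure, Borel liftings exist under the continuum hypothesis (von Neumann and Stone [15]) and in some models where it fails [4]. Shelah [17] showed that consistently there are none. A. H. Stone asked whether a lifting can have its range in a fixed Borel class (see [10, §535]). Elekes and Máthé [9] also record that this was not known to be consistent. We show that it is impossible.

Let $L^\infty(\mathcal N)$ be the quotient of $\mathcal B_{\omega_1}(Y)$ by the functions vanishing outside a member of $\mathcal N$.

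**Theorem B.** *Let $Y$ be Polish, let $\mathcal N$ contain all singletons but not $Y$, and let $1\le\alpha<\omega_1$. No Borel lifting has its range in $\mathbf\Sigma^0_\alpha$. More generally, no operator $L^\infty(\mathcal N)\to\mathcal B_\alpha(Y)$ selects a member of each equivalence class.*

This covers both measure and category. The operator is not assumed to be positive.

### The operator theorems

Call an operator $T:E\to\ell_\infty(Y)$ **thin** if, for every bounded sequence $(e_n)$ in $E$, the set
$$\{(Te_n(y))_{n\in\omega}:y\in Y\}$$
is norm-separable in $\ell_\infty$.

A **kernel** from $Y$ to $Z$ is a norm-bounded family $\mu=(\mu_y)_{y\in Y}$ of signed Borel measures on $Z$ such that $y\mapsto\mu_y(B)$ is Borel for every Borel set $B$. Put $T_\mu f(y)=\int f\,d\mu_y$.

Theorems A and B rest on the next two results, in which $Y,Z$ are Polish and $\alpha<\omega_1$.

**Theorem C.** *If $\Omega$ is the Stone space of a σ-complete Boolean algebra, then every operator $C(\Omega)\to\mathcal B_\alpha(Y)$ is thin.*

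**Theorem D.** *For $\beta\le\omega_1$, every operator $\mathcal B_\beta(Z)\to\mathcal B_\alpha(Y)$ has the form $T_\mu+R$, where $\mu$ is a kernel and $R:\mathcal B_\beta(Z)\to\ell_\infty(Y)$ is thin.*

### Method

Becker and Dougherty [2], following Steel [18] and Stern [19], rule out uncountable families of disjoint Borel uniformizations of bounded rank. They use a Polish topology on tagged trees in which, by retagging, a Borel set of low rank cannot detect high tags modulo meager sets.

We use this idea to prove Theorem C. From an operator that is not thin, we produce sets of bounded rank that read all the tags of a tall tree from its leaves. The operator need not be definable in any sense, so the space of tagged trees must be chosen to fit it. We make this choice node by node, using a transfinite form of the Kuratowski–Ulam theorem.

## 2. Preliminaries

We use standard descriptive set theory as in [12]. In particular, for $\alpha<\omega_1$, a bounded function belongs to $\mathcal B_\alpha(Y)$ exactly when its preimages of open sets are $\mathbf\Sigma^0_{\alpha+1}$ [12, §24]. A *Cantor set* is a homeomorphic copy of $2^\omega$.

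Measures carry the total variation norm, and $\mu|B$ is the restriction of $\mu$ to $B$. If $(\mu_y)$ is a kernel, so are $(|\mu_y|)$ and $(\mu_y^\pm)$, because variation can be computed on a countable generating algebra. For $K$ compact metrizable, the measures representing an operator $C(K)\to\mathcal B_\alpha(Y)$ form a kernel, by the monotone class theorem.

We record two elementary facts.

**(F1)** If $\{\mu_y:y\in Y\}$ is norm-separable, then $T_\mu$ is thin on the bounded Borel functions. Conversely, for $K$ compact metrizable, the measures representing a thin operator on $C(K)$ form a norm-separable set. For the converse, take $(e_n)$ dense in the unit ball.

**(F2)** There are continuous $f_n:Y\to[0,1]$ such that $\{(f_n(y))_n:y\in Y'\}$ is non-separable for every uncountable $Y'\subseteq Y$. Indeed, using a countable base, we can arrange that for all $y\ne y'$ some $n$ has $f_n(y)=1$ and $f_n(y')=0$.

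The first lemma is in the spirit of Rosenthal [16] and Burgess and Mauldin [3].

**Lemma 1.** *Let $\mu$ be a kernel from $Y$ to $Z$ and let $B\subseteq Z$ be Borel. Suppose that $\{\mu_y|B:y\in Y\}$ is not norm-separable. Then there are a Cantor set $C\subseteq Y$, a compact set $F\subseteq B$, a continuous map $\pi:F\to C$ and a real $a\neq0$ such that*
$$\|\pi_*(\mu_y|F)-a\delta_y\|\le |a|/4\qquad(y\in C).$$

*Proof.* Give $B$ a finer zero-dimensional Polish topology with the same Borel sets. The two topologies agree on any set that is compact in the finer one. So we may assume that $Z=B$ is zero-dimensional. Fix a countable algebra $\mathcal U$ of clopen sets that is a base for $Z$.

Choose distinct points $y_\xi$ and compact sets $H_\xi$, for $\xi<\omega_1$, as follows. Take a finite positive measure $\lambda$ with $\mu_{y_\eta}\ll\lambda$ for all $\eta<\xi$. Since $L^1(\lambda)$ is separable, some $\mu_{y_\xi}$ is not absolutely continuous with respect to $\lambda$. By the Hahn decomposition and regularity, there is a compact $\lambda$-null set $H_\xi$ on which $\mu_{y_\xi}$ is nonzero and of constant sign.

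The measures $\mu_{y_\xi}|H_\xi$ are pairwise singular. Pass to an uncountable subfamily, and replace $\mu$ by $-\mu$ if necessary, so that they are all positive and of mass greater than a fixed $c>0$.

Let $\mathcal K(Z)$ be the hyperspace of compact sets. The functions $(y,H)\mapsto\mu_y(H\cap U)$, for $U\in\mathcal U$, are Borel on $Y\times\mathcal K(Z)$. Refine the topology of this product to a Polish topology making them continuous, and fix a complete metric. After discarding countably many of the points $(y_\xi,H_\xi)$, we have a nonempty set $D$ of them without isolated points.

We construct open sets $V_s$ meeting $D$ and sets $U_s\in\mathcal U$, for $s\in2^{<\omega}$, such that:

1. $\mu_y(H\cap U_s)>c$ for all $(y,H)\in V_s$;
2. $V_{s0},V_{s1}$ have closures inside $V_s$, diameters at most $2^{-|s|}$, and disjoint projections to $Y$;
3. $U_{s0},U_{s1}$ are disjoint subsets of $U_s$.

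Start with $U_\emptyset=Z$ and $V_\emptyset=\{(y,H):\mu_y(H)>c\}$. Given $V_s$ and $U_s$, take distinct $(y,H),(y',H')\in D\cap V_s$. By singularity and approximation in measure, there is $U\in\mathcal U$ with
$$\mu_y(H\cap U_s\cap U)>c,\qquad \mu_{y'}(H'\cap (U_s\setminus U))>c.$$
Put $U_{s0}=U_s\cap U$ and $U_{s1}=U_s\setminus U$, and let $V_{s0},V_{s1}$ be small neighbourhoods of the two points.

For $x\in2^\omega$, let $(y_x,H_x)$ be the point of $\bigcap_kV_{x|k}$. It depends continuously on $x$, and $C_0=\{y_x:x\in2^\omega\}$ is a Cantor set. The sets $F_x=H_x\cap\bigcap_kU_{x|k}$ are pairwise disjoint, and $\mu_{y_x}(F_x)\ge c$.

The set $\{(x,z):z\in F_x\}$ is closed in the compact space $2^\omega\times\bigcup_xH_x$, and it projects injectively to $Z$. Hence $F_0=\bigcup_xF_x$ is compact, and the map $\pi:F_0\to C_0$ with value $y_x$ on $F_x$ is continuous.

For $y\in C_0$, the measure $\sigma_y=\pi_*(\mu_y|F_0)$ satisfies $\sigma_y(\{y\})\ge c$. So there are a rational $a>0$ and a clopen set $N\subseteq C_0$ with
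$$y\in N\quad\text{and}\quad\|\sigma_y|N-a\delta_y\|\le a/4.$$
For some pair $(a,N)$, the Borel set of such $y$ is uncountable, so it contains a Cantor set $C$. Take $F=\pi^{-1}(C)$. ∎

The second lemma is a version of the classical diagonal argument for functions that cannot be split into countably many functions of lower class; compare [5].

**Lemma 2.** *Let $C$ be a Cantor set and $\gamma<\omega_1$. There are $\mathbf\Pi^0_{\gamma+1}$ sets $H_n\subseteq C$ for which no functions $g_n\in\mathcal B_\gamma(C)$ and $h_n:C\to\mathbb R$ satisfy both of the following:*

* *$\{(h_n(y))_n:y\in C\}$ is a separable subset of $\ell_\infty$;*
* *$|1_{H_n}-g_n-h_n|\le1/4$ on $C$ for every $n$.*

*Proof.* Identify $C$ with $(2^\omega)^\omega$. Let $U\subseteq2^\omega\times C$ be a universal $\mathbf\Sigma^0_{\gamma+1}$ set, and put $H_n=\{y:(y(n),y)\notin U\}$.

Suppose that $g_n,h_n$ exist. By separability, there are points $y_k$ such that the sets
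$$C_k=\{y:\sup_n|h_n(y)-h_n(y_k)|<1/4\}$$
cover $C$. For $y\in C_k$, we have $y\in H_k$ if and only if $g_k(y)+h_k(y_k)>1/2$. This inequality defines a $\mathbf\Sigma^0_{\gamma+1}$ subset of $C$, say the section $U_{x_k}$.

Let $y=(x_k)_k$, and choose $k$ with $y\in C_k$. Then $y\in H_k\iff(x_k,y)\in U\iff y\notin H_k$, a contradiction. ∎

## 3. Tagged trees and category

### The spaces of taggings

Fix $1\le\gamma<\omega_1$. We build a countable well-founded tree $\Lambda$ with a rank function $\operatorname{rk}$.

The root has rank $\gamma+2$, and nodes of rank $0$ are leaves. A node $t$ of positive rank has one child $ts$ for each $s\in2^{<\omega}$. If $\operatorname{rk}t=\rho+1$, all its children have rank $\rho$. If $\operatorname{rk}t$ is a limit, fix a strictly increasing sequence $\rho_k$ converging to it, and put $\operatorname{rk}(ts)=\rho_{|s|}$. Let $L$ be the set of leaves and $I=\Lambda\setminus L$.

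The *family* of $t\in I$ consists of $t$ and its children. Two distinct nodes are *neighbours* if they lie in a common family. A node of rank greater than $\eta$ has only finitely many children of rank less than $\eta$. Applying this to a node and to its parent gives:

$$\text{a node of rank}>\eta\text{ has only finitely many neighbours of rank}<\eta.\tag{1}$$

Let $r\in(2^\omega)^I$. The *$r$-admissible* nodes are the nodes $ts$ for which $s$ is an initial segment of $r(t)$. The root is not admissible. Let $V_r$ be the set of *taggings* $v:\Lambda\to\{0,1\}$ such that

* every node tagged $1$ is $r$-admissible, and
* every family contains exactly one node tagged $1$.

This is a $G_\delta$ subset of $2^\Lambda$, hence a Polish space. For a finite partial function $p$ from $\Lambda$ to $\{0,1\}$, put $N(p)=\{v\in V_r:p\subseteq v\}$. Then

$$N(p)\neq\emptyset\iff p^{-1}(1)\text{ consists of admissible nodes, no two of them neighbours.}\tag{2}$$

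Necessity is clear. For sufficiency, tag the root $0$ and work downwards. If $t$ is tagged $1$, tag all its children $0$. If $t$ is tagged $0$, tag exactly one child $1$. This is the child in $p^{-1}(1)$ if there is one. Otherwise it is any admissible child such that neither it nor any of its descendants is in $\operatorname{dom}p$. A node tagged $1$ in this process never has a child in $p^{-1}(1)$, so the resulting tagging extends $p$.

The next lemma is our form of the Retagging Lemma [2, Lemma 6]. Its proof also follows the pattern of Miller's rank lemma for α-forcing [14].

**Lemma 3.** *For every $r$, and all $\mathbf\Sigma^0_\gamma$ sets $S_u\subseteq2^L$ $(u\in\Lambda)$, the set*
$$W=\{v\in V_r:\ \text{for all }u\in\Lambda,\ \ v(u)=1\iff v|L\in S_u\}$$
*is meager in $V_r$.*

*Proof.* For $\eta\ge1$, let $\tau_\eta$ be the topology on $V_r$ generated by the coordinates of rank less than $\eta$. Topological terms without qualification refer to the full product topology.

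*Step 1: the interior of a $\tau_\eta$-closed set $H$ is $\tau_{\eta+1}$-open.*

Suppose that $v\in V_r$, that $P$ is finite, and that $N(v|P)\subseteq H$. Let $P'$ consist of the nodes of $P$ of rank at most $\eta$, together with all nodes of rank less than $\eta$ that neighbour a node of $P$ of rank greater than $\eta$. By (1), $P'$ is finite. It suffices to prove that $N(v|P')\subseteq H$.

Let $w\in N(v|P')$, and let $Q$ be a finite set of nodes of rank less than $\eta$. Since $P\cap Q\subseteq P'$, the union $v|P\cup w|Q$ is a function. We check that it satisfies (2).

Otherwise there are neighbours $t\in P$ and $u\in Q$ with $v(t)=w(u)=1$. If $\operatorname{rk}t\le\eta$, then $t\in P'$, so $w(t)=w(u)=1$. If $\operatorname{rk}t>\eta$, then $u\in P'$, so $v(t)=v(u)=1$. Both are impossible.

Thus every $\tau_\eta$-neighbourhood of $w$ meets $N(v|P)\subseteq H$. Hence $w\in H$.

*Step 2: if $S\subseteq 2^L$ is $\mathbf\Sigma^0_\eta$, then $\{v:v|L\in S\}$ differs from a $\tau_\eta$-open set by a meager set.*

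This is clear for $\eta=1$. For $\eta>1$, write $S$ as a countable union of $\mathbf\Pi^0_{\eta_k}$ sets with $\eta_k<\eta$. By induction, the preimage of the $k$th set differs by a meager set from a $\tau_{\eta_k}$-closed set. That closed set differs from its interior by a nowhere dense set, and the interior is $\tau_\eta$-open by Step 1.

*Step 3.* Suppose that the Borel set $W$ is not meager. Then it is comeager in some nonempty $N(p)$. Choose a child $t$ of the root such that neither $t$ nor any of its descendants lies in $\operatorname{dom}p$. Let $u$ be an admissible child of $t$. Then $\operatorname{rk}u=\gamma$, and $N(p\cup\{(u,1)\})\ne\emptyset$ by (2).

By Step 2, there is a $\tau_\gamma$-open set $O$ such that
$$v(u)=1\iff v\in O\qquad\text{for comeager many }v\in N(p).\tag{3}$$
So we can choose $v\in N(p)\cap O$. Take a finite set $Q$ of nodes of rank less than $\gamma$ with $N(v|Q)\subseteq O$. Since $u\notin Q\cup\operatorname{dom}p$, criterion (2) shows that $N(p\cup v|Q\cup\{(u,0)\})$ is nonempty. The equivalence in (3) fails throughout this open set, a contradiction. ∎

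### A common parametrization

For $r\in(2^\omega)^I$ and $n\in\omega^I$, define $v_{r,n}\in V_r$ by tagging the root $0$ and setting
$$v_{r,n}(ts)=1\iff v_{r,n}(t)=0\ \text{ and }\ s=r(t)|n(t).$$
The map $(r,n)\mapsto v_{r,n}\in2^\Lambda$ is continuous. We need two further properties.

**(P1)** The tag $v_{r,n}(t)$ does not depend on $r(t)$. If this tag is $1$, then changing $r(t)$ leaves the whole tagging $v_{r,n}$ unchanged.

**(P2)** For fixed $r$, the map $n\mapsto v_{r,n}$ is continuous and open onto $V_r$. Hence preimages of meager sets are meager.

Property (P1) is immediate from the definition. For (P2), let $q$ be a finite partial function from $I$ to $\omega$. The image of $\{n:q\subseteq n\}$ consists exactly of those $v\in V_r$ such that, for each $t\in\operatorname{dom}q$, either $t$ or its child indexed by $r(t)|q(t)$ is tagged $1$. This set is open.

### A transfinite Kuratowski–Ulam lemma

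Write $X=2^\omega$. In the next lemma, nothing is assumed about how $G(a)$ depends on $a$.

**Lemma 4.** *Let $\theta<\omega_1$. For each $\xi<\theta$ and $a\in X^\xi$, let $G(a)\subseteq X^{[\xi,\theta)}$ be comeager. Then the set of $r\in X^\theta$ such that*
$$r|[\xi,\theta)\in G(r|\xi)\quad\text{for all }\xi<\theta$$
*is dense in $X^\theta$.*

*Proof.* We use induction on $\theta$, the case $\theta=0$ being trivial. For $\eta<\theta$, call $a\in X^\eta$ *good* if, for every $\xi<\eta$, the set
$$\{b\in X^{[\eta,\theta)}:(a|[\xi,\eta))^\frown b\in G(a|\xi)\}$$
is comeager. The empty sequence is good.

*Claim.* If $\zeta<\eta<\theta$ and $a\in X^\zeta$ is good, then $a^\frown e$ is good for a dense set of $e\in X^{[\zeta,\eta)}$.

For $\zeta\le\xi<\eta$ and $d\in X^{[\zeta,\xi)}$, let $G'(d)$ be the set of points of $X^{[\xi,\eta)}$ over which $G(a^\frown d)$ has comeager section. This set is comeager by the Kuratowski–Ulam theorem. By the same theorem and the goodness of $a$, for comeager many $e$ the sequence $a^\frown e$ meets the requirements of goodness for all $\xi<\zeta$. Intersect $G'(\emptyset)$ with this comeager set. The induction hypothesis, applied to $G'$ on the interval $[\zeta,\eta)$, proves the claim.

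A *box* is a product of nonempty open subsets of $X$, all but finitely many equal to $X$. Fix a box $U_0\subseteq X^\theta$. We find a suitable $r\in U_0$.

If $\theta=\eta+1$, choose a good $a\in X^\eta$ in the projection of $U_0$. The last coordinate then has to lie in one nonempty open set and in countably many comeager sets, which is possible.

Suppose that $\theta$ is a limit. Fix $0=\theta_0<\theta_1<\cdots$ with supremum $\theta$. For each $a$, fix dense open sets $O_k(a)$ with $\bigcap_kO_k(a)\subseteq G(a)$. List $\theta\times\omega$, allowing repetitions, as $(\xi_i,k_i)_{i\ge1}$ with $\xi_i<\theta_i$.

We construct good sequences $a_i\in X^{\theta_i}$, each extending the previous one, and decreasing boxes $U_i$, with $a_i$ in the projection of $U_i$. Start with $a_0=\emptyset$. By the claim, extend $a_{i-1}$ to a good $a_i$ in the projection of $U_{i-1}$. By goodness, $a_i$ extends to some $x\in U_{i-1}$ with
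$$x|[\xi_i,\theta)\in O_{k_i}(a_i|\xi_i).$$
Choose a box $U_i\subseteq U_{i-1}$ containing $x$ whose projection to $X^{[\xi_i,\theta)}$ lies in this open set.

The sequence $r=\bigcup_ia_i$ belongs to every $U_i$, since membership in a box is checked coordinatewise. So $r$ is as required. ∎

## 4. Proof of Theorem C

Let $\mathfrak A$ be a σ-complete Boolean algebra, identified with the clopen algebra of its Stone space $\Omega$. The symbol $\bigvee$ denotes suprema in $\mathfrak A$. An element disjoint from each member of a sequence is disjoint from its supremum.

Suppose that $T:C(\Omega)\to\mathcal B_\alpha(Y)$ is not thin. Use the tree of Section 3 with $\gamma=\alpha+1$.

For a countable subalgebra $\mathfrak B\subseteq\mathfrak A$ and $A\in\mathfrak B$, put
$$m^{\mathfrak B}_y(A)=\sup\Big\{\sum_i|T1_{A_i}(y)|:(A_i)\text{ is a finite partition of }A\text{ in }\mathfrak B\Big\}.$$
This is a finitely additive positive measure on $\mathfrak B$ of mass at most $\|T\|$. Enlarging $\mathfrak B$ can only increase $m_y^{\mathfrak B}(A)$. Since the supremum is over a countable set,
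$$\{y:m_y^{\mathfrak B}(A)>d\}\in\mathbf\Sigma^0_\gamma\qquad\text{for every real }d.\tag{4}$$

We shall attach an element $A_u\in\mathfrak A$ to each node $u$. For a finite partial tagging $p$, we then write
$$A[p]=\bigcap_{p(u)=1}A_u\ \cap\bigcap_{p(u)=0}(\Omega\setminus A_u).$$

### Step 1. The leaves

A sequence witnessing that $T$ is not thin lies in the closed span of the indicators of some countable subalgebra $\mathfrak B$. This span is $C(K)$, where $K$ is the Stone space of $\mathfrak B$. By (F1), the measures $\mu_y$ on $K$ representing $T|C(K)$ form a non-separable set. Also $|\mu_y|(A)=m_y^{\mathfrak B}(A)$ for $A\in\mathfrak B$.

Take $C,F,\pi,a$ from Lemma 1. Since $K$ is zero-dimensional and metrizable, it retracts onto $F$. So $\pi$ extends to a continuous map $K\to C$. With $c=3|a|/4$, we have $|\mu_y|(\pi^{-1}\{y\})\ge c$ for all $y\in C$.

Identify $C$ with $2^L$. For $u\in L$, let $A_u\in\mathfrak B$ correspond to the clopen set $\{z\in K:\pi(z)(u)=1\}$. Then
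$$m_y^{\mathfrak B}(A[y|P])\ge c\qquad(y\in2^L,\ P\subseteq L\text{ finite}).\tag{5}$$

### Step 2. The other nodes

Fix an ordering $\prec$ of $2^{<\omega}$ of type $\omega$. Enumerate $I$ as $(t_\xi)_{\xi<\theta}$, with $\theta<\omega_1$, so that ranks are nondecreasing. Thus children precede their parents. Identify $X^I$ with $X^\theta$.

Given $r\in X^I$, define recursively, for $t\in I$ and $s\in2^{<\omega}$,
$$D_{t,s}=A_{ts}\setminus\bigcup_{s'\prec s}A_{ts'},\qquad E_{t,s}=\bigvee_{s'\supseteq s}D_{t,s'},\qquad A_t=\Omega\setminus\bigvee_{k\in\omega}D_{t,r(t)|k}.$$
For fixed $t$, the elements $D_{t,s}$ are pairwise disjoint. Hence $E_{t,s}$ and $E_{t,s'}$ are disjoint whenever $s,s'$ are incomparable.

For $\xi\le\theta$, let $\mathfrak B_\xi$ be the countable algebra generated by

* the algebra $\mathfrak B$,
* the elements $A_{t_\eta}$ with $\eta<\xi$, and
* the elements $E_{t_\eta,s}$ with $\eta\le\xi$, $\eta<\theta$ and $s\in2^{<\omega}$.

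Write $m_y^\xi=m_y^{\mathfrak B_\xi}$. Note that **$\mathfrak B_\xi$ and the elements $E_{t_\xi,s}$ depend only on $r|\xi$.**

### Step 3. Choosing $r$

We claim that there is an $r$ such that, for comeager many $n\in\omega^I$, the tagging $v=v_{r,n}$ and the point $y=v|L$ satisfy
$$v(t_\xi)=1\ \Longrightarrow\ \inf_k m_y^\xi\big(E_{t_\xi,\,r(t_\xi)|k}\big)=0\tag{6}$$
for every $\xi<\theta$.

Fix $\xi<\theta$ and $e\in X^\xi$, and put $t=t_\xi$. The sequence $e$ determines $\mathfrak B_\xi$ and all $E_{t,s}$. By (4), the set
$$\widetilde G(e)=\{(b,n)\in X^{[\xi,\theta)}\times\omega^I:\ (6)\text{ holds at }\xi\text{ for }r=e^\frown b\text{ and }n\}$$
is Borel.

Fix $n$ and all coordinates of $b$ except $r(t)$. We show that (6) fails for only countably many values of $r(t)$. By (P1), the tag $v(t)$ is already determined. If it is $0$, then (6) holds. If it is $1$, then $y$ is also determined, again by (P1). For distinct $x_1,\dots,x_l\in X$, the elements $E_{t,x_i|k}$ are pairwise disjoint when $k$ is large. Therefore
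$$\sum_{i=1}^l\inf_km_y^\xi(E_{t,x_i|k})\le\|T\|.$$
So the infimum is positive for only countably many $x\in X$, as required.

By the Kuratowski–Ulam theorem, $\widetilde G(e)$ is comeager. Hence so is
$$G(e)=\{b:(b,n)\in\widetilde G(e)\text{ for comeager many }n\}.$$
Lemma 4 now gives the claimed $r$, since $\theta$ is countable. Fix this $r$, together with the resulting elements and algebras.

### Step 4. The true tagging keeps mass $c$

Let $v\in V_r$ and $y=v|L$ satisfy (6) for all $\xi<\theta$. We prove by induction on $\xi\le\theta$ that
$$m_y^\xi(A[v|P])\ge c\qquad\text{for all finite }P\subseteq L\cup\{t_\eta:\eta<\xi\}.\tag{7}$$

For $\xi=0$ this follows from (5). At a limit stage, $P$ already occurs at an earlier stage, and the measures increase with $\xi$.

Assume (7) for $\xi<\theta$. Let $t=t_\xi$, and let $P$ be as in (7). We must show that $m_y^{\xi+1}(A[v|(P\cup\{t\})])\ge c$.

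*Case $v(t)=0$.* Exactly one child $ts$ is tagged $1$, and $s$ is an initial segment of $r(t)$. Put $P'=P\cup\{ts':s'\preceq s\}$. Then
$$A[v|P']\subseteq D_{t,s}\subseteq\Omega\setminus A_t.$$
So $A[v|P']\subseteq A[v|(P\cup\{t\})]$, and the induction hypothesis for $P'$ applies.

*Case $v(t)=1$.* All children of $t$ are tagged $0$. Given $\varepsilon>0$, use (6) to choose $k$ such that $E=E_{t,r(t)|k}$ has $m_y^\xi(E)<\varepsilon$. Let $P'$ consist of $P$ and the children of $t$ indexed by $r(t)|i$ for $i<k$.

For $i<k$, the element $D_{t,r(t)|i}$ is disjoint from $A[v|P']$. For $i\ge k$, it is contained in $E$. Hence $A[v|P']\setminus E\subseteq A_t$, and
$$m_y^{\xi+1}\big(A[v|(P\cup\{t\})]\big)\ge m_y^\xi\big(A[v|P']\setminus E\big)\ge c-\varepsilon.$$
Since $\varepsilon$ was arbitrary, this completes the induction.

### Step 5. Reading the tags from the leaves

For each finite partial tagging $p$ and each $u\in\Lambda$, put
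$$S_{p,u}=\{y\in2^L:m_y^\theta(A[p]\cap A_u)>c/2\}.$$
These sets are $\mathbf\Sigma^0_\gamma$ by (4). By Lemma 3, each of the countably many sets
$$W_p=\{v\in V_r:\text{for all }u,\ \ v(u)=1\iff v|L\in S_{p,u}\}$$
is meager.

Let $v,y$ be as in Step 4. There is a finite Borel measure $\kappa$ on $2^\Lambda$ that gives each cylinder $[p]$ the mass $m_y^\theta(A[p])$. By (7), $\kappa(\{v\})\ge c$. Choose a finite $p\subseteq v$ with $\kappa([p]\setminus\{v\})<c/2$.

For any node $u$, the set $\{w\in[p]:w(u)=1\}$ has $\kappa$-measure at least $c$ if $v(u)=1$, and less than $c/2$ if $v(u)=0$. Thus $v\in W_p$.

By Step 3, it follows that $v_{r,n}\in\bigcup_pW_p$ for comeager many $n$. This contradicts (P2), and Theorem C is proved. ∎

## 5. Proof of Theorem B

The algebra $\mathrm{Bor}(Y)/\mathcal N$ is σ-complete, and $L^\infty(\mathcal N)$ is isometric to the space of continuous functions on its Stone space. By Theorem C, every operator $T:L^\infty(\mathcal N)\to\mathcal B_\alpha(Y)$ is thin.

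Suppose that $T$ selects a member of each class, and take the functions $f_n$ of (F2). Outside a single member of $\mathcal N$, we have $T[f_n]=f_n$ for all $n$. The complement of that member is uncountable. So $T$ is not thin, a contradiction.

Now suppose that $\rho$ is a Borel lifting with range in $\mathbf\Sigma^0_\alpha$. Its range is closed under complements, so $1_{\rho(A)}\in\mathcal B_\alpha(Y)$ for every $A$. The map $\sum c_i1_{A_i}\mapsto\sum c_i1_{\rho(A_i)}$ is a linear isometry on the simple elements of $L^\infty(\mathcal N)$. Its continuous extension is an operator of the kind just excluded. ∎

## 6. Proof of Theorem D

We use Dugundji's extension formula [8] in the following form. Let $F$ be a nonempty proper closed subset of a compact metric space $K$. Then there are a locally finite continuous partition of unity $(\varphi_i)_{i\in\omega}$ on $K\setminus F$ and points $q_i\in F$ such that, for every $g\in C(F)$, the function
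$$\widehat g=g\ \text{ on }F,\qquad\widehat g=\sum_ig(q_i)\varphi_i\ \text{ on }K\setminus F$$
is continuous on $K$.

Let $T:\mathcal B_\beta(Z)\to\mathcal B_\alpha(Y)$ be an operator. We may assume that $Z\ne\emptyset$. Fix a metrizable compactification $\overline Z$ of $Z$. Let $(\overline\mu_y)$ be the kernel representing $g\mapsto T(g|Z)$ on $C(\overline Z)$, and put $\mu_y=\overline\mu_y|Z$. We show that $T-T_\mu$ is thin.

Let $(f_n)$ be a sequence in the unit ball of $\mathcal B_\beta(Z)$. Put
$$K=\overline Z\times[-1,1]^\omega,\qquad j(z)=(z,(f_n(z))_n),\qquad\Gamma=j(Z).$$
The set $\Gamma$ is Borel, being the graph of a Borel function on $Z$. The map $j$ is $\mathbf\Sigma^0_{\beta+1}$-measurable, or Borel if $\beta=\omega_1$. So $g\circ j\in\mathcal B_\beta(Z)$ whenever $g$ is bounded and continuous on a subset of $K$ containing $\Gamma$.

Let $(\nu_y)$ be the kernel representing $g\mapsto T(g\circ j)$ on $C(K)$, and put $\rho_y=\nu_y|(K\setminus\Gamma)$.

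**Claim.** *The set $\{\rho_y:y\in Y\}$ is norm-separable.*

Suppose not. Lemma 1 gives a compact set $F\subseteq K\setminus\Gamma$ for which $\{\nu_y|F:y\in Y\}$ is non-separable. Indeed, the measures $\pi_*(\nu_y|F)$, $y\in C$, have mutual distances at least $3|a|/2$.

Take $\varphi_i$ and $q_i$ as above. Since $j(Z)\subseteq K\setminus F$, the formula
$$Jb=\sum_ib_i\,(\varphi_i\circ j)$$
defines an operator $J:\ell_\infty\to\mathcal B_\beta(Z)$. By Theorem C, applied to the algebra $\mathcal P(\omega)$, the operator $TJ$ is thin. Hence so is the operator
$$g\longmapsto TJ\big((g(q_i))_i\big)=T(\widehat g\circ j)$$
on $C(F)$. Its representing measure at $y$ is
$$\nu_y|F+\sum_i\Big(\int_{K\setminus F}\varphi_i\,d\nu_y\Big)\delta_{q_i}.$$
By (F1), these measures form a separable set. The second summand always lies in the separable space of measures carried by $\{q_i:i\in\omega\}$. So $\{\nu_y|F:y\in Y\}$ is separable. This contradiction proves the claim.

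Let $p:K\to\overline Z$ and $x_n:K\to[-1,1]$ be the coordinate maps. Let $\widetilde f_n$ be the extension of $f_n$ by zero to $\overline Z$. Since $x_n\circ j=f_n$ and $p_*\nu_y=\overline\mu_y$, we have
$$Tf_n(y)=\int x_n\,d\nu_y,\qquad T_\mu f_n(y)=\int\widetilde f_n\circ p\,d\nu_y.$$
The two integrands agree on $\Gamma$. Therefore
$$(T-T_\mu)f_n(y)=\int(x_n-\widetilde f_n\circ p)\,d\rho_y.$$
By the claim and (F1), these sequences form a separable subset of $\ell_\infty$ as $y$ ranges over $Y$. ∎

## 7. Proof of Theorem A

Suppose that $T:\mathcal B_\beta(Z)\to\mathcal B_\alpha(Y)$ is onto. By the open mapping theorem, every bounded sequence in $\mathcal B_\alpha(Y)$ is the image of a bounded sequence. Write $T=T_\mu+R$ as in Theorem D.

**Case $\beta>\alpha$.** By (F2), $T$ is not thin. A sum of two thin operators is thin, so $T_\mu$ is not thin. By (F1), the set $\{\mu_y:y\in Y\}$ is non-separable. Take $C,F,\pi,a$ from Lemma 1.

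Let $H_n\subseteq C$ be the sets of Lemma 2 for $\gamma=\alpha$. The sets $\pi^{-1}(H_n)$ are $\mathbf\Pi^0_{\alpha+1}$ in the closed set $F$, hence in $Z$. So their indicators $f_n$ belong to $\mathcal B_{\alpha+1}(Z)\subseteq\mathcal B_\beta(Z)$. Lemma 1 gives
$$|1_{H_n}(y)-a^{-1}T_\mu f_n(y)|\le1/4\qquad(y\in C).$$
The functions $g_n=a^{-1}(Tf_n)|C\in\mathcal B_\alpha(C)$ and $h_n=-a^{-1}(Rf_n)|C$ now contradict Lemma 2.

**Case $\beta<\alpha$.** Fix a countable base $\mathcal O$ of $Z$ that contains $Z$ and is closed under finite unions. Countably many Borel functions on an uncountable Polish space are simultaneously continuous on some Cantor set. So there is a Cantor set $C\subseteq Y$ on which all the functions $y\mapsto\mu_y^\pm(O)$, $O\in\mathcal O$, are continuous.

On $C$, the total masses of $\mu_y^\pm$ are continuous, and the masses of any open set are lower semicontinuous. By the portmanteau theorem, $(T_\mu f)|C$ is continuous for every $f\in\mathcal B_0(Z)$. By dominated convergence and induction,
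$$(T_\mu f)|C\in\mathcal B_\beta(C)\qquad\text{for every }f\in\mathcal B_\beta(Z).$$

Let $H_n\subseteq C$ be the sets of Lemma 2 for $\gamma=\beta$. Their indicators belong to $\mathcal B_{\beta+1}(Y)\subseteq\mathcal B_\alpha(Y)$. Choose a bounded sequence $(f_n)$ with $Tf_n=1_{H_n}$. The functions $g_n=(T_\mu f_n)|C$ and $h_n=(Rf_n)|C$ contradict Lemma 2. ∎

## 8. Consequences and limits

**Corollary.** *Let $K,K'$ be uncountable compact metrizable spaces, and let $\alpha,\beta\le\omega_1$. Then $\mathcal B_\alpha(K)$ and $\mathcal B_\beta(K')$ are isomorphic if and only if $\alpha=\beta$.*

*Proof.* Necessity follows from Theorem A. For sufficiency, Milutin's theorem gives an isomorphism $C(K)\to C(K')$. It and its inverse are represented by kernels. The corresponding integral operators preserve bounded pointwise limits. By induction, they are mutually inverse maps between $\mathcal B_\alpha(K)$ and $\mathcal B_\alpha(K')$. ∎

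**Complex scalars.** Theorem A also holds for complex scalars, because the complex space $\mathcal B_\alpha(Y)$ is real-isomorphic to the real space $\mathcal B_\alpha(Y\times\{0,1\})$.

**Quotients of σ-Stonian spaces.** By Theorem C and (F2), for $Y$ uncountable Polish and $\alpha<\omega_1$, the space $\mathcal B_\alpha(Y)$ is not a quotient of any $C(\Omega)$ with $\Omega$ σ-Stonian. For Polish spaces, this strengthens Dashiell's theorem from complemented subspaces to quotients.

**The hypothesis $\alpha<\omega_1$.** This hypothesis cannot be dropped from Theorem A. Under the continuum hypothesis, every σ-complete Boolean algebra of size continuum is a quotient of $\mathcal P(\omega)$, by Louveau's theorem [13]. Then $\mathcal B_{\omega_1}$ is a quotient of $\ell_\infty$, and $\ell_\infty$ is a quotient of $\mathcal B_1$ by restriction to an infinite discrete set.

**Embeddings.** Our results do not decide whether $\mathcal B_\beta$ can be isomorphic to an uncomplemented subspace of $\mathcal B_\alpha$ when $2\le\alpha<\beta$.
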